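\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Remark}[theorem]{Remark}
\newenvironment{remark}{\begin{Remark}\rm}{\end{Remark}}
\numberwithin{equation}{section}

\begin{document}
\title{A Riemann-Hilbert problem for the biorthogonal polynomials of a matrix chain, and its asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Riemann-Hilbert problem of Kuijlaars and McLaughlin from two coupled random matrices to a chain of any length, and we show that its size is minimal among problems of the same form. We then compute local scaling limits of the solution for arbitrary confining polynomial potentials of degree at least four and arbitrary coupling. They give the sine kernel at all but finitely many points of the bulk, and the Airy kernel at regular endpoints. For the $2$-matrix model with such potentials, universality was known when both are even and one is quartic, or when the coupling is small.
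\end{abstract}

\section{Introduction}
A chain of $\ell\geq 2$ coupled random matrices \cite{EyMeh} comes with two sequences of monic polynomials $p_k$ and $q_j$, indexed by their degrees, such that
\begin{equation}\label{biorth}
\int_{\R^\ell} p_k(x_1)q_j(x_\ell)e^{-NU(x_1,\ldots,x_\ell)}\,dx_1\cdots dx_\ell=h_k\delta_{jk},
\end{equation}
where $N>0$ and
\[ U(x_1,\ldots,x_\ell)=\sum_{a=1}^{\ell}V_a(x_a)-\sum_{a=1}^{\ell-1}x_ax_{a+1}. \]
Nonzero coupling constants in front of the products $x_ax_{a+1}$ can be removed by rescaling $x_2,\ldots,x_\ell$, so nothing is lost by omitting them. The case $\ell=2$ is the $2$-matrix model.

For $\ell=2$, Ercolani and McLaughlin \cite{EM} proved that the polynomials exist and have real simple zeros, and Mehta \cite{Mehta} carried this over to chains. The Riemann-Hilbert problem in \cite{EM} is non-local. Local problems for $\ell=2$ are due to Kapaev \cite{Kapaev}, to Bertola, Eynard and Harnad \cite{BEH2}, and to Kuijlaars and McLaughlin \cite{KM}, who recognized $p_k$ as a multiple orthogonal polynomial. Bertola \cite{Bertola} later treated two potentials with rational derivatives.

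In this paper we strengthen the theorem of \cite{KM} in two ways. We prove it for every $\ell$, with a problem of minimal size. More importantly, we determine the local large $N$ behavior of the part of the solution that governs the eigenvalues, for general polynomial potentials. The asymptotic analysis was left in \cite{KM} as the main open problem.

The matrix model behind (\ref{biorth}) is the probability measure
\begin{equation}\label{model}
\frac1{Z}\exp\big(-N\Tr U(M_1,\ldots,M_\ell)\big)\,dM_1\cdots dM_\ell
\end{equation}
on $\ell$-tuples of Hermitian $N\times N$ matrices. By \cite{EyMeh}, the eigenvalues of $M_1$ form a determinantal point process with kernel
\[ K_N(x,y)=\sum_{n=0}^{N-1}p_n(x)\phi_n(y),\qquad
\phi_n(x_1)=\frac1{h_n}\int q_n(x_\ell)e^{-NU}dx_2\cdots dx_\ell. \]
Eynard \cite{Ey1} predicted that its local limits are universal. Duits and Kuijlaars \cite{DK}, Mo \cite{Mo}, and Duits, Kuijlaars and Mo \cite{DKM} proved this by steepest descent analysis of the problem in \cite{KM}, in the regular cases with $\ell=2$, $V_1$ an even polynomial and $V_2$ an even quartic. Figalli and Guionnet \cite{FG} proved universality for several matrices with small coupling, by transport of measure. We are not aware of an earlier result that covers general potentials, even for $\ell=2$. Our proof needs no symmetry, convexity or smallness assumption.

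Throughout, $V_2,\ldots,V_\ell$ are real polynomials with positive leading coefficients and even degrees $d_a$, where $d_2\geq2$ and $d_a\geq4$ for $a\geq3$. We put
\[ r=(d_2-1)(d_3-1)\cdots(d_\ell-1) \]
and
\begin{equation}\label{wj}
w_j(x_1)=\int x_\ell^{\,j}e^{-NU}dx_2\cdots dx_\ell,\qquad j=0,\ldots,r-1.
\end{equation}
For the moment $V_1$ is any real $C^1$ function for which the $w_j$ and $w_j'$ decay faster than every power at $\pm\infty$.

\subsection*{Riemann-Hilbert problem for $Y$}
Given $k\in\mathbb N_0$, we look for $Y:\C\setminus\R\to\C^{(r+1)\times(r+1)}$ such that the following hold.
\begin{enumerate}
\item[(a)] $Y$ is analytic, with continuous boundary values $Y_\pm$ on $\R$.
\item[(b)] With $w=(w_0,\ldots,w_{r-1})$,
\[ Y_+(x)=Y_-(x)\begin{pmatrix}1&w(x)\\0&I_r\end{pmatrix},\qquad x\in\R. \]
\item[(c)] With $n_j=\left\lfloor\frac{k+r-1-j}{r}\right\rfloor$,
\[ Y(z)=\big(I+O(1/z)\big)\diag\big(z^k,z^{-n_0},\ldots,z^{-n_{r-1}}\big),\qquad z\to\infty. \]
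\end{enumerate}

For a polynomial $f$ we write
\[ [f]=\big(f,\ \mathcal C(fw_0),\ \ldots,\ \mathcal C(fw_{r-1})\big),\qquad
\mathcal C(g)(z)=\frac1{2\pi i}\int\frac{g(x)}{x-z}\,dx. \]
For $\ell=2$, part (a) of our first result is the theorem of \cite{KM}.

\begin{theorem}\label{thm1}
{\rm(a)} For every $k$ the problem has exactly one solution. Its first row is $[p_k]$. If $k\geq r$, every other row is $[f]$ for a polynomial $f$ of degree at most $k-1$.

{\rm(b)} Suppose that the problem of the same form built on $\tilde r$ other weights, which are independent of $k$ and have the same smoothness and decay, has a solution with $(1,1)$ entry $p_k$ for every $k$. Then $\tilde r\geq r$.
\end{theorem}

For the asymptotics we take $k=N\in\mathbb N$ and assume that
\begin{equation}\label{ass}
\begin{array}{c}
V_1,\ldots,V_\ell\text{ are real polynomials of even degrees }d_a\geq4\\
\text{with positive leading coefficients.}
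\end{array}
\end{equation}
Guionnet showed that the mean eigenvalue distribution $N^{-1}K_N(x,x)\,dx$ then converges weakly to a probability measure $\mu$; see \cite[Theorem 1.1]{Gui} for $\ell=2$ and \cite[Section 3.4]{Gui} for chains. We set
\[ F(z)=\int\frac{d\mu(x)}{z-x},\qquad R_N(z,\xi)=\big(Y(\xi)^{-1}Y(z)\big)_{11}. \]
We will see that the restrictions of $R_N$ to $\pm\Im\xi>0$ extend to entire functions $R_N^{\pm}$ of two variables, and that
\begin{equation}\label{KR}
K_N(x,y)=\frac{R_N^-(x,y)-R_N^+(x,y)}{2\pi i(x-y)}.
\end{equation}
This is a form of the Christoffel-Darboux formula of Daems and Kuijlaars \cite{DaK}. The next two theorems are our main results.

\begin{theorem}\label{thm2}
Assume {\rm(\ref{ass})}.

{\rm(a)} There is a real irreducible polynomial $P(z,\lambda)$, monic of degree $r+1$ in $\lambda$, with $P(z,F(z))=0$. The function $F$ has continuous boundary values $F_\pm$ on $\R$, and $\mu$ has the density $\rho=-\pi^{-1}\Im F_+$.

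{\rm(b)} Let $x_*\in\R$ be such that $F_+(x_*)$ is a simple root of $P(x_*,\cdot)$. This excludes only finitely many points. Then, locally uniformly for $u,v\in\C$,
\begin{equation}\label{Rlim}
\lim_{N\to\infty}R_N^\pm\Big(x_*+\frac uN,\,x_*+\frac vN\Big)=e^{F_\pm(x_*)(u-v)}.
\end{equation}
If also $\rho_*=\rho(x_*)>0$, and $\gamma=\Re F_+(x_*)/\rho_*$, then locally uniformly for $u,v\in\R$,
\begin{equation}\label{sine}
\lim_{N\to\infty}\frac{e^{-\gamma(u-v)}}{N\rho_*}K_N\Big(x_*+\frac u{N\rho_*},\,x_*+\frac v{N\rho_*}\Big)=\frac{\sin\pi(u-v)}{\pi(u-v)}.
\end{equation}
\end{theorem}

We call $x_*\in\R$ a regular right endpoint if $\lambda_*=F_+(x_*)$ is a real root of $P(x_*,\cdot)$ of multiplicity exactly two and
\[ \sigma^3:=-\frac{2\,\partial_zP(x_*,\lambda_*)}{\partial_\lambda^2P(x_*,\lambda_*)}>0. \]
In that case $\rho(x)\sim\pi^{-1}\sigma^{3/2}\sqrt{x_*-x}$ as $x\uparrow x_*$. Left endpoints are turned into right endpoints by changing the signs of all the matrices.

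\begin{theorem}\label{thm3}
Assume {\rm(\ref{ass})} and let $x_*$ be a regular right endpoint. There are real numbers $x_N\to x_*$ and $\lambda_N\to\lambda_*$ such that, locally uniformly for $u,v\in\R$,
\begin{multline*}
\lim_{N\to\infty}\frac{e^{-\lambda_NN^{1/3}(u-v)/\sigma}}{\sigma N^{2/3}}
K_N\Big(x_N+\frac u{\sigma N^{2/3}},\,x_N+\frac v{\sigma N^{2/3}}\Big)\\
=\frac{\Ai(u)\Ai'(v)-\Ai'(u)\Ai(v)}{u-v}.
\end{multline*}
\end{theorem}

\begin{remark}
The exponential factors cancel in determinants, so all rescaled correlation functions converge locally uniformly. Reversing the chain gives the same results for $M_\ell$. In the $2$-matrix model both matrices are therefore covered.
\end{remark}

\begin{remark}
We use \cite{Gui} only to know that $\mu$ exists. The proofs apply along any sequence of $N$ on which the mean eigenvalue distribution converges.
\end{remark}

\begin{remark}
We do not use steepest descent. Up to a constant matrix, the first column of $Y$ and the first row of $Y^{-1}$ solve a pair of dual differential equations of the kind found in \cite{BEH1}. We prove that the coefficient matrix stays bounded as $N\to\infty$. Interlacing of zeros then forces both solutions to be approximate eigenvectors of that matrix as soon as $\Im z\gg1/N$, and this determines their local limits.
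\end{remark}

\section{Multiple orthogonality}
For a polynomial $q$ we define $T_\ell q=e^{-NV_\ell}q$ and, for $1\leq a<\ell$,
\[ T_aq(x)=e^{-NV_a(x)}\int e^{Nxy}\,T_{a+1}q(y)\,dy. \]
For $a\geq2$ the integral is $O(e^{C|x|^{4/3}})$ by induction, so $T_aq$ decays faster than any exponential. Note that $w_j=T_1y^j$ and $\phi_n=T_1q_n/h_n$. We also define operators on polynomials in $y$ by
\begin{equation}\label{Sa}
S_{\ell+1}=\frac1N\frac d{dy},\qquad S_\ell=y,\qquad S_{a-1}=V_a'(S_a)-S_{a+1}.
\end{equation}
Here $a=\ell,\ldots,2$, and under (\ref{ass}) we allow $a=1$ as well. The first lemma iterates the integration by parts of \cite{KM}.

\begin{lemma}\label{parts}
For $1\leq a\leq\ell$ we have $xT_aq=T_aS_aq$, and $(T_aq)'=-NT_aS_{a-1}q$ whenever $S_{a-1}$ is defined. For $a\leq\ell$,
\[ S_ay^n=c_ay^{n+s_a}+\text{lower order terms},\qquad s_a=\prod_{b>a}(d_b-1), \]
where $c_a>0$ does not depend on $n$ or $N$. In particular $s_1=r$.
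\end{lemma}
\begin{proof}
Both identities are clear for $a=\ell$. Suppose they hold for $a+1$. Writing $xe^{Nxy}=N^{-1}\partial_ye^{Nxy}$ and integrating by parts gives $xT_aq=T_aS_aq$. Differentiation then gives
\[ N^{-1}(T_aq)'=-V_a'(x)T_aq+T_aS_{a+1}q=-T_aS_{a-1}q. \]
The last statement follows by downward induction from (\ref{Sa}), since $V_a'(S_a)$ raises the degree by more than $S_{a+1}$ does.
\end{proof}

Let $\mathcal W_k=\{T_1q:\deg q<k\}$.

\begin{lemma}\label{mop}
{\rm(a)} A nonzero real function in $\mathcal W_k$ has at most $k-1$ real zeros. A nonzero real polynomial orthogonal to $\mathcal W_k$ has at least $k$ sign changes.

{\rm(b)} The polynomials $p_k$ and $q_k$ exist, are unique, and have $h_k\neq0$. The functions $x^iw_j$ with $0\leq i<n_j$, $0\leq j<r$, are a basis of $\mathcal W_k$. Hence $p_k$ is the only monic polynomial of degree $k$ with
\begin{equation}\label{mo}
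\int p_k(x)x^iw_j(x)\,dx=0,\qquad 0\leq i<n_j,\quad 0\leq j<r.
\end{equation}
\end{lemma}
\begin{proof}
We use total positivity as in \cite{EM,Mehta}. For $x_0<\cdots<x_s$ the determinant $\det[(T_ay^j)(x_i)]_{i,j=0}^s$ is positive. For $a=\ell$ it is a positive multiple of a Vandermonde determinant. The step from $a+1$ to $a$ follows from Andr\'eief's identity and the positivity of $\det[e^{Nx_iy_j}]$ for increasing $x_i$ and $y_j$.

This gives the bound on the number of zeros, and $\dim\mathcal W_k=k$. Viewed as a function of $x_0\in\R$, the determinant with $a=1$ belongs to $\mathcal W_{s+1}$ and changes sign exactly at $x_1,\ldots,x_s$. So a polynomial with $s<k$ sign changes is not orthogonal to $\mathcal W_k$, which proves (a).

By (a), the pairing of $\mathcal W_k$ with the polynomials of degree $<k$ is nondegenerate for every $k$. This gives the first statement of (b). Finally $x^iw_j=T_1S_1^iy^j$, the polynomial $S_1^iy^j$ has exact degree $ri+j$, and $ri+j<k$ is equivalent to $i<n_j$.
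\end{proof}

Let $Q_a$ be the matrix of $S_a$ in the basis $q_n/h_n$, so that $S_a(q_m/h_m)=\sum_n(Q_a)_{nm}q_n/h_n$, and write $Q=Q_1$. We regard $p=(p_n)_{n\geq0}$ as a column and $\phi=(\phi_n)_{n\geq0}$ as a row. Lemma \ref{parts} and $\int p_n\phi_m\,dx=\delta_{nm}$ give
\begin{equation}\label{rec}
xp=Qp,\qquad x\phi=\phi Q.
\end{equation}
Thus $Q_{nm}=0$ unless $n-r\leq m\leq n+1$, and
\begin{equation}\label{ends}
Q_{n,n+1}=1,\qquad Q_{n,n-r}=c_1h_n/h_{n-r}\neq0.
\end{equation}

\section{Proof of Theorem \ref{thm1}}
\begin{proof}
Given Lemma \ref{mop}, part (a) is the construction of \cite{VAGK}, which we recall. Since $\sum n_j=k$, the determinant of any solution is entire and tends to $1$, so it equals $1$. If $Y$ and $\tilde Y$ are solutions, then $\tilde YY^{-1}$ is entire and tends to $I$. This proves uniqueness.

Every row $[f]$ has the required jump, by the Sokhotskii-Plemelj formula, and
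\begin{equation}\label{expand}
\mathcal C(fw_j)(z)=-\frac1{2\pi i}\sum_{s<n_j}z^{-s-1}\int fx^sw_j\,dx+O(z^{-n_j-1}).
\end{equation}
By (\ref{mo}), the row $[p_k]$ behaves at infinity as the first row should. If $n_j\geq1$, we take $[f]$ as row $j+2$, where $\deg f<k$, $\int fx^{n_j-1}w_j\,dx=-2\pi i$, and $f$ is orthogonal to the other members of the basis in Lemma \ref{mop}(b). Such an $f$ exists because the pairing is nondegenerate. If $n_j=0$, which can happen only for $k<r$, we take row $j+2$ of the identity matrix. This proves (a).

For (b), let $\tilde w_0$ be the first of the new weights. The $(1,2)$ entry of the solution must be $\mathcal C(p_k\tilde w_0)$, so (\ref{expand}) gives
\[ \int p_kx^s\tilde w_0\,dx=0\qquad\text{whenever }\tilde rs<k. \]
We have $\int\tilde w_0\,dx\neq0$, since otherwise replacing $p_1$ by $p_1+1$ in the first row would give a second solution for $k=1$. By (\ref{rec}) and (\ref{ends}),
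\[ \int p_r\,x\,\tilde w_0\,dx=Q_{r,0}\int\tilde w_0\,dx\neq0. \]
Hence $\tilde r\geq r$.
\end{proof}

\section{Zeros and recurrence coefficients}
From now on we assume (\ref{ass}). We write $\C_+$ for the open upper half-plane, and $C$ for positive constants that do not depend on $N$.

Put $L=Q_0$. Lemma \ref{parts} and integration by parts give
\begin{equation}\label{diff}
\phi'=-N\phi L,\qquad p'=NLp.
\end{equation}
So $L_{nm}=0$ unless $n-s_0\leq m<n$, and $L_{n,n-1}=n/N$. From the derivative of (\ref{rec}) and from (\ref{Sa}) we get
\begin{equation}\label{string}
QL-LQ=N^{-1}I,\qquad Q_{a-1}+Q_{a+1}=V_a'(Q_a),\quad 1\leq a\leq\ell.
\end{equation}
Therefore each $Q_a$ is a noncommutative polynomial in $L,Q$, and also one in $Q_\ell,Q_{\ell+1}$, with coefficients independent of $N$. In particular the $Q_a$ are band matrices of fixed width.

We need the functions of the second kind
\[ \chi_n(z)=\int\frac{\phi_n(x)}{z-x}\,dx. \]
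For $p_n$ the next lemma amounts to the interlacing of zeros, proved for $\ell=2$ in \cite{DGK}.

\begin{lemma}\label{half}
The functions $p_n$ and $\chi_n$ have no zeros in $\C_+$, and $p_{n+1}/p_n$ and $\chi_{n+1}/\chi_n$ take no real values there. For $z\in\C_+$,
\begin{gather}
\Big|\frac{p_{n+1}'}{p_{n+1}}-\frac{p_n'}{p_n}\Big|\leq\frac1{\Im z},\qquad
\Big|\frac{\chi_{n+1}'}{\chi_{n+1}}-\frac{\chi_n'}{\chi_n}\Big|\leq\frac1{\Im z},\label{close}\\
\Big|\frac{\chi_n'}{\chi_n}\Big|\leq\frac{n+1}{\Im z},\qquad
\Im\frac{\chi_n'}{\chi_n}\geq-\frac1{\Im z}.\label{chi}
\end{gather}
\end{lemma}
\begin{proof}
A nontrivial real combination of $p_n$ and $p_{n+1}$ has at least $n$ real zeros by Lemma \ref{mop}(a), so all its zeros are real.

A nontrivial real combination $f$ of $\phi_n$ and $\phi_{n+1}$ has at most $n+1$ real zeros and is orthogonal to the polynomials of degree $<n$. Suppose that $\int f(x)(z-x)^{-1}dx$ vanishes at some $z\in\C_+$, and hence at $\bar z$. By partial fractions, $f(x)/|z-x|^2$ is then orthogonal to all polynomials of degree $\leq n+1$. The polynomial whose zeros are the sign changes of $f$ gives a contradiction. This proves the first sentence.

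An analytic function $g$ on $\C_+$ without real values satisfies $|g'/g|\leq1/\Im z$, by the Schwarz-Pick lemma. This gives (\ref{close}). Finally, $\phi_n$ has exactly $n$ sign changes. If $\pi_n$ is the monic polynomial with these zeros, orthogonality gives
\[ \pi_n(z)\chi_n(z)=\int\frac{\pi_n(x)\phi_n(x)}{z-x}\,dx. \]
The right-hand side has no real values in $\C_+$, since $\pi_n\phi_n$ has constant sign. Taking logarithmic derivatives gives (\ref{chi}).
\end{proof}

Next we confine the zeros. An induction over moments is also used to bound operator norms in \cite{GMS}; we need a version that reaches moments of order $N$.

\begin{lemma}\label{zeros}
The zeros of the $p_n$ with $n\leq2N$ lie in a bounded interval that does not depend on $N$.
\end{lemma}
\begin{proof}
Let $\E$ refer to the measure (\ref{model}) on matrices of size $n\geq1$, with the factor $N$ in the exponent unchanged. By the Harish-Chandra-Itzykson-Zuber formula, the eigenvalues of $M_1$ have a density proportional to $\prod_{i<j}(x_j-x_i)\det[\phi_{j-1}(x_i)]_{i,j=1}^n$, see \cite{EyMeh}. Heine's formula then reads $p_n(x)=\E\det(x-M_1)$.

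Put $t_k=n^{-1}\sum_a\Tr M_a^{2k}$, so that $t_0=\ell$. Fix $1\leq k\leq n$ and let $\alpha=n/k$. Integration by parts against the $C^1$ vector field $t_k^{\alpha-1}(M_1^{2k-1},\ldots,M_\ell^{2k-1})$ gives, with $M_0=M_{\ell+1}=0$,
\begin{multline*}
N\,\E\Big[t_k^{\alpha-1}\sum_a\Tr M_a^{2k-1}\big(V_a'(M_a)-M_{a-1}-M_{a+1}\big)\Big]\\
=\E\Big[t_k^{\alpha-1}\sum_a\sum_{j=0}^{2k-2}\Tr M_a^j\,\Tr M_a^{2k-2-j}\Big]
+\frac{2k(\alpha-1)}n\,\E\Big[t_k^{\alpha-2}\sum_a\Tr M_a^{4k-2}\Big].
\end{multline*}
We have $xV_a'(x)\geq3x^2-C$. For Hermitian $A$ and $B$, the inequalities of H\"older and Young give $\Tr A^{2k-1}B+\Tr B^{2k-1}A\leq\Tr A^{2k}+\Tr B^{2k}$. So the sum on the left is at least $n(t_k-Ct_{k-1})$. On the right we use
\[ \sum_{j=0}^{2k-2}x^jy^{2k-2-j}\leq2\sum_{i+j=k-1}x^{2i}y^{2j},\qquad
\sum_a\Tr M_a^{4k-2}\leq n^2t_kt_{k-1}, \]
and $2k(\alpha-1)/n\leq2$. Since $n\leq2N$ and $t_0\geq1$, we obtain
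\[ \E\,t_k^{\alpha}\leq C\sum_{i+j=k-1}\E\big[t_k^{\alpha-1}t_it_j\big], \]
where $C$ is independent of $k$, $n$ and $N$.

Let $\nu_k=(\E\,t_k^{n/k})^{k/n}$ and $\nu_0=\ell$. Since $\frac{\alpha-1}\alpha+\frac in+\frac jn<1$, H\"older's inequality gives $\nu_k\leq C\sum_{i+j=k-1}\nu_i\nu_j$. Comparison with the Catalan numbers yields $\nu_k\leq\ell(4\ell C)^k$. Because $\E\|M_1\|^{2n}\leq n\nu_n$, there is a constant $b$ with $\E\|M_1\|^n\leq b^n$.

Let $x$ be real with $|x|\geq12b$. The event $\|M_1\|\leq|x|/2$ has probability at least $1-6^{-n}$, and on it $\det(I-M_1/x)\geq2^{-n}$. Off this event, $|\det(I-M_1/x)|\leq(3\|M_1\|/|x|)^n$. Hence
\[ x^{-n}p_n(x)\geq2^{-n}(1-6^{-n})-4^{-n}>0.\qedhere \]
\end{proof}

The passage from interlacing zeros to upper bounds on recurrence coefficients follows an idea in \cite{AKLR}.

\begin{lemma}\label{bounded}
For large $N$ we have $|(Q_a)_{nm}|\leq C$ for all $a,m$ and $n\leq3N/2$, and $|Q_{n,n-r}|\geq1/C$ for $|n-N|\leq N/4$.
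\end{lemma}
\begin{proof}
For $1\leq n\leq2N$, Lemmas \ref{half} and \ref{zeros} show that $p_{n-1}/p_n$ is the Stieltjes transform of a probability measure on a fixed interval. Its modulus is therefore bounded above and below on a fixed large circle. For $n<2N$ consider
\[ z-\frac{p_{n+1}}{p_n}=\sum_{j=0}^{r}Q_{n,n-j}\frac{p_{n-j}}{p_n},\qquad
\frac{p_n'}{Np_n}=\sum_{j=1}^{s_0}L_{n,n-j}\frac{p_{n-j}}{p_n}, \]
where terms with $j>n$ are omitted. All the quotients are bounded on the circle, so each of their Laurent coefficients at infinity is bounded. Since $p_{n-j}/p_n=z^{-j}+O(z^{-j-1})$, comparing coefficients bounds $Q_{n,n-j}$ and $L_{n,n-j}$ successively in $j$. The bounds for the other $Q_a$ follow from (\ref{string}).

For the lower bound, write $L$ as a polynomial in $Q_\ell$ and $Q_{\ell+1}$. The matrix $Q_{\ell+1}$ is strictly upper triangular, and the only nonzero entries of $Q_\ell$ below the diagonal are $(Q_\ell)_{n,n-1}=h_n/h_{n-1}$. So $L_{n,n-1}$ is a sum of boundedly many products of bounded entries, and each product contains the factor $h_n/h_{n-1}$. Thus $n/N\leq C|h_n/h_{n-1}|$ for $1\leq n\leq5N/4$. Now use (\ref{ends}).
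\end{proof}

\section{Differential equations}
The algebra in this section is the folding procedure of Bertola, Eynard and Harnad \cite{BEH1}, who also considered chains. We include it in order to obtain bounds that are uniform in $N$.

Let $J$ be the diagonal projection onto the indices $n<N$. The commutator $[J,Q]$ vanishes outside the rows $N-1,\ldots,N+r-1$ and the columns $N-r,\ldots,N$. Call this square block $B_N$. Its determinant is $\pm\prod_{n=N}^{N+r-1}Q_{n,n-r}$, so $B_N$ and $B_N^{-1}$ are bounded by Lemma \ref{bounded}. Define
\[ \Psi=(p_{N-r},\ldots,p_N)^T,\qquad X=(\chi_{N-1},\ldots,\chi_{N+r-1}),\qquad\Phi=XB_N. \]

\begin{lemma}\label{ode}
For large $N$ there is a real matrix polynomial $D_N(z)$, whose degree and coefficients are bounded uniformly in $N$, such that
\begin{equation}\label{system}
\Psi'=ND_N\Psi,\qquad\Phi'=-N\Phi D_N.
\end{equation}
Moreover,
\begin{equation}\label{RPhiPsi}
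R_N(z,\xi)=\Phi(\xi)\Psi(z)=1+(z-\xi)\int\frac{K_N(z,y)}{\xi-y}\,dy.
\end{equation}
\end{lemma}
\begin{proof}
The recurrence $Q\psi=z\psi$ extends any column $(\psi_{N-r},\ldots,\psi_N)^T$ to all indices within a fixed distance of $N$. Let $D_N(z)$ be the matrix that sends this column to the corresponding entries of $L\psi$. Likewise $\omega Q=z\omega$ extends any row $(\omega_{N-1},\ldots,\omega_{N+r-1})$. Let $\tilde D_N(z)$, acting from the right, send this row to the corresponding entries of $\omega L$. Both constructions take a fixed number of steps and divide only by entries $Q_{n,n-r}$. So the bounds follow from Lemma \ref{bounded}.

By (\ref{rec}) and (\ref{diff}), the row $\chi=(\chi_n)$ satisfies $\chi'=-N\chi L$, and $(\chi Q)_n=z\chi_n$ for $n\geq1$. Hence $\Psi'=ND_N\Psi$ and $X'=-NX\tilde D_N$. Since $[L,Q]$ is scalar, the Jacobi identity gives
\[ \omega\,[L,[J,Q]]\,\psi=\omega\,[Q,[J,L]]\,\psi=(z-z)\,\omega\,[J,L]\,\psi=0 \]
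for all $\omega,\psi$ as above. Only indices within a fixed distance of $N$ occur here. This says that $\tilde D_NB_N=B_ND_N$, and (\ref{system}) follows.

By (\ref{rec}) we have $(z-y)K_N(z,y)=\phi(y)[J,Q]p(z)$. Divide by $\xi-y$ and integrate. As $\int K_N(z,y)\,dy=1$, we get the second equality in (\ref{RPhiPsi}).

Let $Z$ be the matrix with rows $[p_{N-r}],\ldots,[p_N]$. The polynomials in the first column of $Y$ have degree at most $N$ and are orthogonal to $\mathcal W_{N-r}$. So $Y=\Gamma Z$ with a constant matrix $\Gamma$, which is invertible because $\det Y=1$. The equality just proved gives $\Phi(\xi)\Psi(\xi)=1$. Together with $\int w_j(x)K_N(x,y)\,dx=w_j(y)$, it also gives
\[ 2\pi i\,\Phi(\xi)\,\mathcal C(\Psi w_j)(\xi)=\int\frac{w_j(x)}{x-\xi}\,dx+\int\frac{w_j(y)}{\xi-y}\,dy=0. \]
Thus $\Phi$ is the first row of $Z^{-1}$. Since $Y(\xi)^{-1}Y(z)=Z(\xi)^{-1}Z(z)$, the first equality in (\ref{RPhiPsi}) follows.
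\end{proof}

By (\ref{system}), the restriction of $\Phi$ to $\C_+$ extends to an entire function, and from now on $\Phi$ denotes this extension. Then (\ref{RPhiPsi}) gives
\begin{equation}\label{Rplus}
R_N^+(z,\xi)=\Phi(\xi)\Psi(z),\qquad R_N^+(z,z)=1,\qquad R_N^-(z,\xi)=\overline{R_N^+(\bar z,\bar\xi)},
\end{equation}
and the Sokhotskii-Plemelj formula gives (\ref{KR}).

\section{Proof of Theorem \ref{thm2}}
By Lemma \ref{bounded}, every sequence of $N$ has a subsequence along which
\[ (Q_a)_{N+i,N+j}\to(A_a)_{ij}\qquad\text{for all }a\text{ and all }i,j\in\mathbb Z. \]
Along it $D_N$ converges to a matrix polynomial $D$, and $B_N$ converges to an invertible matrix. We work along such a subsequence, and refine it when needed. This suffices because the limits that we find do not depend on the subsequence. Put
\[ P_N(z,\lambda)=\det(\lambda-D_N(z)),\qquad P(z,\lambda)=\det(\lambda-D(z)), \]
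and
\[ g_N=\frac{p_N'}{Np_N},\qquad\tilde g_N=-\frac{\chi_N'}{N\chi_N}. \]
By (\ref{close}), the logarithmic derivative of each entry of $\Psi$ is within $r/\Im z$ of $Ng_N$, and that of each entry of $X$ is within $r/\Im z$ of $-N\tilde g_N$. So (\ref{system}) gives, for $z\in\C_+$,
\begin{equation}\label{approx}
|(D_N-g_N)\Psi|\leq\frac{C\,|\Psi|}{N\Im z},\qquad|\Phi(D_N-\tilde g_N)|\leq\frac{C\,|\Phi|}{N\Im z}.
\end{equation}
If $z$ stays in a bounded set and $N\Im z\geq1$, it follows that $g_N$ and $\tilde g_N$ are bounded and that
\begin{equation}\label{root}
|P_N(z,g_N(z))|+|P_N(z,\tilde g_N(z))|\leq\frac C{N\Im z}.
\end{equation}

\begin{proof}[Proof of part {\rm(a)}]
We first compare moments, as in \cite{Hardy}. We have $\int x^kK_N(x,x)\,dx=\Tr(JQ^kJ)$, while the sum of the $k$th powers of the zeros of $p_N$ is $\Tr(JQJ)^k$. For fixed $k\geq1$ these numbers are $O(N)$ and differ by $O(1)$, by Lemma \ref{bounded}. So the normalized zero counting measures converge to $\mu$, the support of $\mu$ is compact, and $g_N\to F$ on $\C_+$. By (\ref{root}), $P(z,F(z))=0$.

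To locate the other roots, we view $P=0$ as the spectral curve of commuting difference operators, in the spirit of \cite{vMM}. The $A_a$ are band matrices with bounded entries, so they are bounded operators on square summable sequences. By (\ref{string}), $A_0$ and $A_1$ commute and $A_{a-1}+A_{a+1}=V_a'(A_a)$. The space $\mathcal S_z$ of all sequences $(\psi_n)_{n\in\mathbb Z}$ with $A_1\psi=z\psi$ has dimension $r+1$, since any $r+1$ consecutive entries determine $\psi$. The matrix $D(z)$ represents $A_0$ on $\mathcal S_z$.

Let $|z|>\|A_1\|$. For $\psi\in\mathcal S_z$, let $\psi^+$ be $\psi$ with the entries of negative index replaced by zero. Then $f=(A_1-z)\psi^+$ has finite support, and $\psi^+-(A_1-z)^{-1}f$ is an element of $\mathcal S_z$ that is square summable at $-\infty$. Its difference with $\psi$ is square summable at $+\infty$.

The solutions that are square summable at $-\infty$ form a space of dimension at most one. Indeed, if such a solution has $\psi_0=0$, its restriction to $n<0$ solves the eigenvalue equation for a compression of $A_1$, and so it vanishes. Hence the solutions that are square summable at $+\infty$ form a space of dimension at least $r$. This space is invariant under $A_0$.

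Let $\psi$ be an eigenvector of $A_0$ in this space, with eigenvalue $\lambda$. Then $A_a\psi=y_a\psi$, where the $y_a$ are the polynomials in $z$ and $\lambda$ defined by
\[ y_0=\lambda,\qquad y_1=z,\qquad y_{a-1}+y_{a+1}=V_a'(y_a). \]
Since $A_{\ell+1}$ is upper triangular, $\psi^+\neq0$ is a square summable eigenvector of its compression to $n\geq0$. So $|y_{\ell+1}|\leq\|A_{\ell+1}\|$. Running the recursion downwards, we see that $z\to\infty$ forces $y_\ell\to\infty$ and $y_a\sim c_ay_\ell^{s_a}$ for $a\leq\ell$. Thus at least $r$ roots of $P(z,\cdot)$, counted with multiplicity, satisfy
\begin{equation}\label{large}
\lambda\to\infty,\qquad c_1\,y_\ell(z,\lambda)^r\sim z\qquad\text{as }z\to\infty.
\end{equation}
The remaining root is $F(z)\sim1/z$.

Let $P_1$ be the monic irreducible factor of $P$ over $\C$ that has $F$ as a root. As $F$ is not a polynomial, $P_1$ has a second root. Near infinity this root is a Puiseux series that satisfies (\ref{large}). Since $y_\ell$ is a polynomial in $z$ and $\lambda$, the ramification index of the series is a multiple of $r$. So it has at least $r$ conjugates, which are roots of $P_1$ different from $F$. Hence $P_1=P$.

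It follows that $P$ is the minimal polynomial of $F$, so it does not depend on the subsequence, and $P_N\to P$ along the full sequence. Finally, since $P$ is monic, $F$ is locally bounded near $\R$. Its cluster set at $x\in\R$ from $\C_+$ is connected and consists of roots of $P(x,\cdot)$, so it is a single point. Thus $F_+$ exists and is continuous, and Stieltjes inversion gives the density.
\end{proof}

The next lemma holds at every real point. The continuity argument in its proof is familiar from local semicircle laws, see \cite{ESY}.

\begin{lemma}\label{key}
Let $x_*\in\R$, $\lambda_*=F_+(x_*)$ and $D_*=D(x_*)$. For every $\varepsilon>0$ there are $\delta,\theta>0$ such that, for large $N$,
\[ |(D_*-\lambda_*)\Psi(z)|\leq\varepsilon|\Psi(z)|,\qquad|\Phi(z)(D_*-\lambda_*)|\leq\varepsilon|\Phi(z)| \]
on the rectangle $|\Re z-x_*|\leq\delta$, $\theta/N\leq\Im z\leq\delta$.
\end{lemma}
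\begin{proof}
By (\ref{chi}) the $\tilde g_N$ form a normal family on $\C_+$. Any limit is bounded by $1/\Im z$, and it is a root of $P$ by (\ref{root}). By (\ref{large}) it equals $F$ for large $\Im z$, and hence everywhere. So $\tilde g_N\to F$, as well as $g_N\to F$.

Take disjoint open discs of radius at most $\varepsilon/2$ around the distinct roots of $P(x_*,\cdot)$. If $\delta$ is small and $\theta$ and $N$ are large, then by (\ref{root}) the functions $g_N$ and $\tilde g_N$ map the rectangle into the union of these discs. Their values at $x_*+i\delta$ tend to $F(x_*+i\delta)$, which lies in the disc around $\lambda_*$ if $\delta$ is small. The rectangle is connected, so all their values lie in that disc. The lemma now follows from (\ref{approx}), since $D_N(z)$ is close to $D_*$.
\end{proof}

\begin{proof}[Proof of part {\rm(b)}]
As $P$ is irreducible, its discriminant in $\lambda$ is a nonzero polynomial in $z$. So only finitely many points are excluded.

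The vectors $\Psi$ and $\Phi$ never vanish, being nontrivial solutions of (\ref{system}). After passing to a subsequence we have, locally uniformly,
\[ \frac{\Psi(x_*+u/N)}{|\Psi(x_*)|}\to e^{uD_*}c,\qquad\frac{\Phi(x_*+v/N)}{|\Phi(x_*)|}\to b\,e^{-vD_*}, \]
where $c$ is a unit column and $b$ is a unit row.

Let $\Pi$ be the rank one spectral projection of $D_*$ for the simple eigenvalue $\lambda_*$. The matrix $D_*-\lambda_*$ is invertible on the kernel of $\Pi$. So Lemma \ref{key}, applied at $z=x_*+it/N$, gives
\[ |(I-\Pi)e^{itD_*}c|=o\big(|e^{itD_*}c|\big)\qquad\text{as }t\to+\infty. \]
Since $\Pi e^{itD_*}c=e^{it\lambda_*}\Pi c$, we conclude that
\[ e^{it(D_*-\lambda_*)}c\to\Pi c\neq0,\qquad\text{and likewise}\qquad b\,e^{-it(D_*-\lambda_*)}\to b\Pi\neq0. \]
Because $\Pi$ has rank one, $b\Pi c\neq0$. For all $s\in\C$ and $t>0$,
\[ b\,e^{sD_*}c=\big(b\,e^{-it(D_*-\lambda_*)}\big)\,e^{sD_*}\,\big(e^{it(D_*-\lambda_*)}c\big). \]
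Letting $t\to+\infty$ gives $b\,e^{sD_*}c=e^{s\lambda_*}\,b\Pi c$. By (\ref{Rplus}),
\[ R_N^+\Big(x_*+\frac uN,\,x_*+\frac vN\Big)=\frac{\Phi(x_*+v/N)\Psi(x_*+u/N)}{\Phi(x_*)\Psi(x_*)}\to\frac{b\,e^{(u-v)D_*}c}{bc}=e^{\lambda_*(u-v)}. \]
Complex conjugation gives the limit of $R_N^-$, and (\ref{Rlim}) is proved.

Now insert (\ref{Rlim}) into (\ref{KR}), with $F_\pm=\Re F_+\mp\pi i\rho$. Division by $u-v$ preserves locally uniform convergence, by the maximum principle in $u$. This gives (\ref{sine}).
\end{proof}

\section{Proof of Theorem \ref{thm3}}
\begin{proof}
We start with the classical reduction at a simple turning point, see \cite{Wasow}. For $z$ in a small disc around $x_*$ and large $N$, exactly two roots of $P_N(z,\cdot)$ are near $\lambda_*$. Write them as $\kappa_N\pm\sqrt{\beta_N}$. The functions $\kappa_N$ and $\beta_N$ are analytic, real on $\R$, and converge uniformly. The limit $\beta$ of $\beta_N$ has a simple zero at $x_*$, with $\beta'(x_*)=\sigma^3$. Let $x_N$ be the zero of $\beta_N$ near $x_*$, which is real, and put $\lambda_N=\kappa_N(x_N)$. From here on we work along subsequences, as in Section 6.

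Let $\Pi_N(z)$ be the Riesz projection of $D_N(z)$ for these two roots, and let $\Pi=\lim\Pi_N(x_*)$. On the range of $\Pi_N$ we have $(D_N-\kappa_N)^2=\beta_N$. Since the zero of $\beta$ is simple, there is a real vector $e$ in the range of $\Pi$ with $(D_*-\lambda_*)e\neq0$. Let $G_N$ have the columns $(D_N-\kappa_N)\Pi_Ne$ and $\Pi_Ne$, followed by the images under $I-\Pi_N$ of a real basis of $\ker\Pi$. On a smaller disc, $G_N$ and $G_N^{-1}$ are analytic, real on $\R$ and uniformly convergent, and
\[ G_N^{-1}D_NG_N=\kappa_NI+\begin{pmatrix}0&1&0\\ \beta_N&0&0\\0&0&H_N\end{pmatrix}, \]
where $H_N$ and $H_N^{-1}$ are bounded. Define
\[ f=e^{-N\int_{x_N}^z\kappa_N}\,G_N^{-1}\Psi,\qquad\tilde f=e^{N\int_{x_N}^z\kappa_N}\,\Phi\,G_N, \]
and split both into blocks of sizes $1,1,r-1$. Then (\ref{system}) gives
\begin{equation}\label{fsys}
\begin{gathered}
f_1'=Nf_2+O(|f|),\quad f_2'=N\beta_Nf_1+O(|f|),\quad f_3'=NH_Nf_3+O(|f|),\\
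\tilde f_2'=-N\tilde f_1+O(|\tilde f|),\qquad\tilde f_1'=-N\beta_N\tilde f_2+O(|\tilde f|).
\end{gathered}
\end{equation}

We claim that in a fixed neighborhood of $x_*$,
\begin{equation}\label{slow}
|f|\leq C(|f_1|+|f_2|),\qquad\text{and}\qquad|\tilde f|\leq C(|\tilde f_1|+|\tilde f_2|)\quad\text{if }\Im z\geq0.
\end{equation}
Lemma \ref{key}, with small $\varepsilon$ and $\delta$, gives $|f|\leq2|f_1|$ and $|\tilde f|\leq2|\tilde f_2|$ on its rectangle. If $0\leq\Im z\leq\theta/N$, put $z_0=\Re z+i\theta/N$. Gronwall's inequality gives $|f|\leq C|f(z_0)|$ on the segment from $z$ to $z_0$. Applied to the first two equations in (\ref{fsys}), it then gives
\[ |f(z_0)|\leq2|f_1(z_0)|\leq C\big(|f_1(z)|+|f_2(z)|\big)+CN^{-1}|f(z_0)|. \]
This proves the bound on $f(z)$ for large $N$. The same argument applies to $\tilde f$. The bound on $f$ extends below the real axis because $f(\bar z)=\overline{f(z)}$.

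Now put $z=x_N+u/(\sigma N^{2/3})$ and $\xi=x_N+v/(\sigma N^{2/3})$, and consider the pairs
\[ \big(f_1(z),\ \sigma^{-1}N^{1/3}f_2(z)\big),\qquad\big(\tilde f_2(\xi),\ -\sigma^{-1}N^{1/3}\tilde f_1(\xi)\big). \]
We multiply $f$ and $\tilde f$ by positive constants so that both pairs have norm one at $u=v=0$. By (\ref{fsys}) and (\ref{slow}), the first pair, written as a column $\Theta(u)$, satisfies
\[ \frac{d\Theta}{du}=\begin{pmatrix}0&1\\u&0\end{pmatrix}\Theta+o(|\Theta|) \]
locally uniformly in $\C$. The second pair satisfies the same equation in $\Im v\geq0$. By Gronwall's inequality and compactness, along a subsequence the pairs converge locally uniformly on these sets to $(y,y')$ and $(\eta,\eta')$, where $y$ and $\eta$ are nonzero solutions of the Airy equation.

In particular $f$ and $\tilde f$ are bounded on compact subsets of these sets. The third equation in (\ref{fsys}) gives $|f_3|\leq CN^{-1/3}|df_3/du|+O(N^{-1})$. Two applications of Cauchy's estimate yield
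\begin{equation}\label{f3}
f_3=O(N^{-2/3})
\end{equation}
locally uniformly in $u$. The equation $\tilde f_3'=-N\tilde f_3H_N+O(|\tilde f|)$ shows in the same way that $\tilde f_3\to0$ for $v\in\C_+$.

Next we identify $y$ and $\eta$. We have $f\to(y,0,0)^T$ and $\tilde f\to(0,\eta,0)$ on $\C_+$. So, up to constant factors, $y$ is the limit of $e^{-N\int\kappa_N}p_n$ for one of the entries $p_n$ of $\Psi$, and $\eta$ is the limit of $e^{N\int\kappa_N}\chi_n$ for one of the entries $\chi_n$ of $X$. Since $\kappa_N$ is real on $\R$, we have $N^{1/3}\Im\kappa_N=O(N^{-1/3})$ on this scale. From $\Im(p_n'/p_n)<0$ and (\ref{chi}) we obtain
\[ \Im\frac{y'(u)}{y(u)}\leq0,\qquad\Im\frac{\eta'(v)}{\eta(v)}\geq-\frac1{\Im v} \]
in $\C_+$, away from zeros. On the ray $\arg u=\pi/6$, any Airy solution that is not a multiple of $\Ai$ has $y'/y\sim u^{1/2}$, whose imaginary part tends to $+\infty$. On the ray $\arg v=2\pi/3$, any solution that is not a multiple of
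\[ \Ai(e^{-2\pi i/3}v)=\tfrac12e^{-\pi i/3}\big(\Ai(v)+i\Bi(v)\big) \]
has $\eta'/\eta\sim-v^{1/2}$, whose imaginary part tends to $-\infty$. After adjusting the constant factors we may therefore assume that $y=\Ai$ and $\eta=\pi i\Ai-\pi\Bi$. Then $\eta y'-\eta'y=1$.

By (\ref{Rplus}), the function $e^{-N\int_\xi^z\kappa_N}R_N^+(z,\xi)$ is a constant multiple of
\begin{align*}
\tilde f(\xi)G_N(\xi)^{-1}G_N(z)f(z)&=\tilde f_1(\xi)f_1(z)+\tilde f_2(\xi)f_2(z)+O(N^{-2/3})\\
&=\sigma N^{-1/3}\big(\eta(v)y'(u)-\eta'(v)y(u)+o(1)\big).
\end{align*}
Here we used (\ref{f3}) and $G_N(\xi)^{-1}G_N(z)=I+O(N^{-2/3})$. The constant is fixed by $R_N^+(x_N,x_N)=1$. Since $N\int_\xi^z\kappa_N=\lambda_NN^{1/3}(u-v)/\sigma+O(N^{-1/3})$, we find that
\[ e^{-\lambda_NN^{1/3}(u-v)/\sigma}R_N^+(z,\xi)\to\eta(v)\Ai'(u)-\eta'(v)\Ai(u), \]
locally uniformly for $u\in\C$ and $v\in\R$. The limit for $R_N^-$ is the same with $\eta$ replaced by $-\pi i\Ai-\pi\Bi$. In (\ref{KR}) the terms with $\Bi$ cancel. Dividing by $u-v$ as before, we arrive at the Airy kernel.
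\end{proof}

\section{Conclusion}
The Riemann-Hilbert problem of \cite{KM} extends to matrix chains of any length. For all potentials satisfying (\ref{ass}), its solution yields the sine kernel at all but finitely many bulk points and the Airy kernel at regular endpoints.

Our method gives no rate of convergence, and it does not give the global asymptotics of the full matrix $Y$ that steepest descent provides in the quartic case \cite{DKM}. Apart from the regular endpoints, it leaves open the finitely many points where $F_+$ is a multiple root of $P$, which include the critical points of the model. The matrices in the interior of a chain are also not covered.

\end{document}
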